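\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Av}{\operatorname{Av}}

\title[Hydrodynamic limit for non-cooperative lattice gases]{Hydrodynamic Limit for Non-cooperative Lattice Gases\\ with degenerate rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the diffusive hydrodynamic limit for every non-cooperative kinetically constrained lattice gas. The dynamics is not perturbed, the rates need not be of gradient type, the dimension is arbitrary, and the initial profile is any measurable function with values in $[0,1]$. The initial law must have asymptotically maximal entropy, as product measures do, and we show that this property propagates in time. It is not needed if the profile avoids an interval $(0,\rho_*]$, where $\rho_*<1$ depends on the model. For the particle system of Gon\c{c}alves, Landim and Toninelli this gives the porous medium equation for all initial profiles, including those which vanish. The main step is a local entropy estimate which prevents the formation of blocked regions. We also show that the theorem is false for the Kob--Andersen model, which is cooperative.
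\end{abstract}

\maketitle

\section{Introduction}

The aim of this article is to derive the nonlinear diffusion equation
\begin{equation}\label{pde}
\begin{cases}
\partial_t\rho=\nabla\cdot\big(D(\rho)\nabla\rho\big),\\
\rho(0,\cdot)=\rho_0(\cdot),
\end{cases}
\end{equation}
for an arbitrary initial profile, from exclusion processes whose jump rates vanish on some configurations. The basic example is the \textbf{porous medium equation} $\partial_t\rho=\Delta\rho^m$. Its characteristic features appear where the density vanishes: the support spreads at finite speed, and the solution need not be smooth at its edge \cite{Vaz}.

Our particle systems are \emph{kinetically constrained lattice gases} (KCLG). A particle may jump to an empty neighboring site only if the surrounding configuration satisfies a constraint. Bernoulli measures are reversible, but so are many other measures, such as those carried by blocked configurations. A KCLG is \emph{non-cooperative} if some finite group of particles can travel through any environment and rearrange it.

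Gon\c{c}alves, Landim and Toninelli \cite{GLT} obtained the porous medium equation from a non-cooperative KCLG of gradient type. Their main theorem assumes that $\rho_0$ is of class $C^{2+\epsilon}$ and bounded away from $0$ and $1$, and that the initial law has entropy $o(N^d)$ relative to a product measure. To reach other profiles they added slow unconstrained jumps, and they proposed the extension to non-gradient rates as a problem. Blondel, Canc\`es, Sasada and Simon \cite{BCSS} considered vanishing profiles for the unperturbed model in dimension one, but their preprint carries a notice that one step of the proof is missing. Blondel \cite{B} classified the stationary measures in that dimension. For general non-cooperative models, Shapira \cite{S2} proved that the diffusion coefficient is positive, extended the relaxation time estimates of \cite{BT}, and left the hydrodynamic limit open. The non-gradient method \cite{V,Q,FUY} applies once the constraint is softened \cite{S1}. To our knowledge no hydrodynamic limit was known for a non-gradient KCLG with its hard constraint.

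Here we prove the hydrodynamic limit for all non-cooperative KCLG. Smoothness of the profile, its lower and upper bounds, and the gradient condition are all removed, and no jumps are added. In dimension one this covers every monotone KCLG which is ergodic at all densities \cite{S4}. The statement does not extend to cooperative models, as we show by an example. Whether the Kob--Andersen model follows \eqref{pde} from an exactly product initial law is not decided here.

The idea is the following. In the limit, each macroscopic point is either \emph{active}, that is, in local equilibrium, or free of mobile clusters. We have no description of the second phase, which may well carry a current, and we do not need one. An active region cannot suddenly become inactive, because its entropy would have to drop. Nor can mass leak out through the places where the active density tends to zero, because the entropy production would be infinite. So the active mass never decreases. Initially it is the total mass, and hence the second phase stays empty.

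Several tools are adapted from earlier work. The entropy production bound is that of \cite{GPV}, and paths built from mobile clusters come from \cite{BT,GLT}. Our local entropy estimate is a version of Fritz's \cite{Fr}, modified to survive conditioning. Convergence of the specific entropy was studied by Kosygina \cite{Ko}. Our two-blocks estimate is in the spirit of Funaki's use of Young measures \cite{Fu}. For closed forms we follow Varadhan's scheme \cite{V}, \cite[Appendix 3]{KL}, with a cut-off by conditional expectations as in \cite{FGW}. The new point there is a bound which replaces the spectral gap of the constrained dynamics. A related duality for diffusion coefficients is studied in \cite{S3}. The uniqueness proof follows Chen and Perthame \cite{CP}.

The paper is organized as follows. Section \ref{results} defines the models and states the results. Section \ref{entropy} proves the hydrodynamic limit, postponing three ingredients: the Persistence Lemma (section \ref{persistence}), the description of closed forms (section \ref{closed}) and the uniqueness of weak solutions (section \ref{unique}). Section \ref{blocked} contains the counterexamples.

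\section{Statement of results}\label{results}

Let $\T^d_N$ be the discrete torus and $\eta\in\{0,1\}^{\T_N^d}$ a configuration. We write $\tau_x$ for translations, $\eta^{x,y}$ for $\eta$ with the values at $x$ and $y$ exchanged, and $\nabla_{x,y}F(\eta)=F(\eta^{x,y})-F(\eta)$. Fix local functions $c_1,\dots,c_d\ge0$ with $c_j(\eta^{0,e_j})=c_j(\eta)$. For a bond $b=(x,x+e_j)$ put $c_b=\tau_xc_j$, and let
\[
\LL F=\sum_b c_b\nabla_bF .
\]
We denote by $\PP_{\mu^N}$ the law of the process $\eta_t$ with generator $N^2\LL$ and initial law $\mu^N$, and by $\mu^N_t$ the law of $\eta_t$. The Bernoulli product measures $\nu_\alpha$ are reversible. We put $\tilde F(\alpha)=E_{\nu_\alpha}[F]$, $\chi(\alpha)=\alpha(1-\alpha)$ and $\Lambda_n=\{-n,\dots,n\}^d$. An exchange $\eta\to\eta^b$ is \emph{allowed} if $c_b(\eta)>0$.

\begin{definition}\label{nc}
The rates are \textbf{non-cooperative} if there is a finite nonempty set $M\subset\Z^d$, the \textbf{mobile cluster}, with the following property. If two configurations on $\Z^d$ differ by a permutation of finitely many sites, and each has a fully occupied translate of $M$, then they are joined by a finite sequence of allowed exchanges.
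\end{definition}

We assume this throughout, and set
\[
k=|M|,\qquad g(\eta)=\prod_{x\in M}\eta(x).
\]
Every finite set containing $M$ is again a mobile cluster. Whether a given sequence of exchanges is allowed depends on finitely many sites. Hence, by compactness, if the permutation and the two translates lie in a finite set $B$, the sequence can be taken from a \emph{finite list} depending only on $B$.

\begin{remark}
In \cite{GLT,S2} one asks for a finite group of particles which can be shifted by fixed local sequences of jumps, and which permits an exchange ahead of itself in each direction. This implies Definition \ref{nc}. Indeed, bring the group to a distant bond, exchange, and retrace the route. This shows that, for a large cube $B$, if $B$ is occupied then each connected component of $B^c$ can be permuted at will. Let $M$ be the union of $B$ and a disjoint translate in the direction $e_1$. In both configurations use the first cube to carry the particles of the second to a common translate $B'$, far away in the direction $e_1$. Then use $B'$ to match the two configurations.
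\end{remark}

The main examples are the rates of \cite{GLT},
\begin{equation}\label{rates}
c_j(\eta)=\sum_{i=0}^{m-1}\ \prod_{\substack{l=-i\\ l\ne0,1}}^{m-i}\eta(le_j),\qquad m\ge2,
\end{equation}
which for $m=2$ read $\eta(-e_j)+\eta(2e_j)$, and their non-gradient versions $\min(c_j,1)$. In both cases a cube of side $m$ can be shifted line by line, and it permits the exchange of the two sites ahead of it.

A \emph{form} is a family $v=(v_1,\dots,v_d)$ of functions with $v_j(\eta^{0,e_j})=-v_j(\eta)$. We write $v_b=\tau_xv_j$ for $b=(x,x+e_j)$, and
\[
(v,v')_\mu=\frac12\sum_{j}E_\mu[c_jv_jv'_j].
\]
Define the forms $\xi^i$ and, for $F$ local, the \emph{exact forms} $\mathrm dF$ by
\[
\xi^i_j=\delta_{ij}\big(\eta(0)-\eta(e_j)\big),\qquad (\mathrm dF)_j=\sum_{x\in\Z^d}\nabla_{0,e_j}\tau_xF .
\]
The \textbf{diffusion matrix} is the symmetric matrix given by the Green--Kubo variational formula
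\begin{equation}\label{GK}
p\cdot D(\alpha)p=\frac1{\chi(\alpha)}\inf_F\,(p\cdot\xi+\mathrm dF,\ p\cdot\xi+\mathrm dF)_{\nu_\alpha},\qquad p\in\R^d,\quad 0<\alpha<1 .
\end{equation}
It is bounded, nonnegative and Borel in $\alpha$, and we use nothing else about it. We set $D(0)=D(1)=0$. For the gradient rates \eqref{rates} the infimum is attained at $F=0$, so that $D(\alpha)=m\alpha^{m-1}\mathrm{Id}$ on $(0,1)$.

\begin{definition}\label{weak}
A measurable $\rho:[0,T]\times\T^d\to[0,1]$ is a \textbf{weak solution} of \eqref{pde} if the following conditions hold.
\begin{itemize}
\item[(i)] $\max(\rho,\eps)\in L^2(0,T;H^1(\T^d))$ for every $\eps>0$. This defines $\nabla\rho$ on $\{\rho>0\}$, and we set $\nabla\rho=0$ elsewhere.
\item[(ii)] $\iint_{\{\rho>0\}}\rho^{-1}\,\nabla\rho\cdot D(\rho)\nabla\rho\,du\,dt<\infty$.
\item[(iii)] $\int(\rho(t)-\rho_0)\phi\,du=-\int_0^t\!\int\nabla\phi\cdot D(\rho)\nabla\rho\,du\,dt'$ for every $t$ and every smooth $\phi$.
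\end{itemize}
\end{definition}

For the rates \eqref{rates} we have $D(\rho)\nabla\rho=\nabla\rho^m$, and $\rho$ is the usual weak solution of the porous medium equation.

As usual, $(\mu^N)_N$ is \textbf{associated} to $\rho_0$ if $N^{-d}\sum_x\phi(x/N)\eta(x)\to\int\phi\rho_0$ in $\mu^N$-probability for every continuous $\phi$. Let $S(\mu)=-\sum_\eta\mu(\eta)\log\mu(\eta)$ be the Shannon entropy and $H(\mu|\nu)$ the relative entropy. Let $h(\alpha)$ and $h(\alpha'|\alpha)$ be the same quantities for Bernoulli variables. For a continuous $\gamma:\T^d\to(0,1)$, let $\nu^N_\gamma$ be the product measure with densities $\gamma(x/N)$. If $(\mu^N)_N$ is associated to $\rho_0$, a direct computation gives
\begin{equation}\label{HS}
N^{-d}H(\mu^N|\nu^N_\gamma)=\int h(\rho_0|\gamma)+\int h(\rho_0)-N^{-d}S(\mu^N)+o(1).
\end{equation}
Since $\inf_\gamma\int h(\rho_0|\gamma)=0$, it follows that
\begin{equation}\label{maxent}
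\limsup_{N\to\infty} N^{-d}S(\mu^N)\le\int h(\rho_0).
\end{equation}

\begin{definition}
A sequence $(\mu^N)_N$ is \textbf{well prepared} for $\rho_0$ if it is associated to $\rho_0$ and $N^{-d}S(\mu^N)\to\int h(\rho_0)$.
\end{definition}

We shall often use Marton's inequality \cite{M}. If $\nu$ is a product measure on $\{0,1\}^\Lambda$ and $G$ changes by at most $K/|\Lambda|$ when one site is flipped, then for every $\mu$
\begin{equation}\label{marton}
|E_\mu G-E_\nu G|\le K\sqrt{H(\mu|\nu)/|\Lambda|}.
\end{equation}
Also $E_\nu|G-E_\nu G|\le K|\Lambda|^{-1/2}$, by the Efron--Stein inequality.

\begin{remark}\label{prepared}
Let $\nu^N$ be product measures whose densities $\gamma_N(x)\in[0,1]$ satisfy $\gamma_N([Nu])\to\rho_0(u)$ in $L^1$. If $H(\mu^N|\nu^N)=o(N^d)$, then $(\mu^N)_N$ is well prepared. Indeed, it is associated to $\rho_0$ by \eqref{marton}. With $p_x=E_{\mu^N}[\eta(x)]$ we have
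\[
H(\mu^N|\nu^N)=\sum_xh(p_x|\gamma_N(x))+\Big(\sum_xh(p_x)-S(\mu^N)\Big),
\]
and both terms are nonnegative, hence $o(N^d)$. Thus well prepared sequences exist for every $\rho_0$, and they include those considered in \cite[Theorem 2.1]{GLT}.
\end{remark}

\begin{theorem}\label{main}
Let the rates be non-cooperative, let $d\ge1$, and let $\rho_0:\T^d\to[0,1]$ be measurable. Then \eqref{pde} has a unique weak solution $\rho$. If $(\mu^N)_N$ is well prepared for $\rho_0$, then $(\mu^N_t)_N$ is well prepared for $\rho(t,\cdot)$ for every $t>0$. Moreover, for every local function $F$ and every continuous $\phi$,
\begin{equation}\label{loceq}
\frac1{N^d}\sum_{x\in\T^d_N}\phi\Big(\frac xN\Big)\tau_xF(\eta_t)\xrightarrow[N\to\infty]{}\int_{\T^d}\phi(u)\tilde F(\rho(t,u))\,du
\end{equation}
in probability.
\end{theorem}

Call a measure $\mu$ on $\{0,1\}^{\Z^d}$ reversible if $c_b\,d\mu$ is invariant under $\eta\mapsto\eta^b$ for every $b$. Let $\rho_*$ be the supremum of $E_\mu[\eta(0)]$ over translation invariant reversible probability measures with $E_\mu[g]=0$. Clearly $\rho_*\le1-1/k$. The next result applies, for instance, to deterministic initial configurations.

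\begin{theorem}\label{second}
If $\rho_0(u)\notin(0,\rho_*]$ for almost every $u$, the conclusions of Theorem \ref{main} hold for every sequence $(\mu^N)_N$ associated to $\rho_0$.
\end{theorem}

Finally, we show the limits of these statements. The two-dimensional Kob--Andersen model, with particles and holes interchanged, has rate $1$ at the bond $(x,y)$ if both $x$ and $y$ have an occupied neighbor outside $\{x,y\}$, and rate $0$ otherwise. It is ergodic at every density in $(0,1)$ \cite{TBF}.

\begin{proposition}\label{counter}
\textup{(a)} For the rates \eqref{rates} with $d=1$ and $m=2$ we have $\rho_*=1/3$. Theorem \ref{second} is false if $\rho_*$ is replaced by a smaller number.

\textup{(b)} For the Kob--Andersen model and every continuous nonconstant $\rho_0:\T^2\to(0,1)$, there is a well prepared sequence for which the density does not follow \eqref{pde}.
\end{proposition}

\section{The Entropy Method}\label{entropy}

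In this section we prove Theorems \ref{main} and \ref{second}. Fix $T>0$. Double integrals are over $[0,T]\times\T^d$ unless stated otherwise.

\subsection{Reduction to deterministic limits}
We work with probability measures $\Q^N$ on trajectories such that
\begin{equation}\label{dom}
\Q^N\le K_N\,\PP_{\mu^N},\qquad \log K_N=o(N^d),
\end{equation}
where $N$ may run along a subsequence. We write $\E$ for the expectation under $\Q^N$ and $q_t$ for the law of $\eta_t$. Such a sequence is \emph{admissible} if $q_0$ is associated to $\rho_0$ and the two random fields
\begin{equation}\label{fields}
(t,u)\mapsto\eta_t([Nu]),\qquad (t,u)\mapsto\tau_{[Nu]}g(\eta_t)
\end{equation}
converge in probability, for the weak-$*$ topology of $L^\infty$, to \emph{deterministic} functions $\rho$ and $w$.

\begin{proposition}\label{key}
Let $(\Q^N)$ be admissible. Assume that $q_0$ is well prepared, or that $\rho_0\notin(0,\rho_*]$ almost everywhere. Then $\rho$ has a version which is a weak solution of \eqref{pde}, and $q_t$ is associated to $\rho(t,\cdot)$ for every $t$. For every local $F$, the function $\E[\tau_{[Nu]}F(\eta_t)]$ converges weak-$*$ to $\tilde F(\rho(t,u))$. In particular $w=\rho^k$.
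\end{proposition}

\begin{proof}[Proof of Theorems \ref{main} and \ref{second}]
Fix $K\ge1$ and let $\mu'^N\le K\mu^N$ be probability measures. They are associated to $\rho_0$, and they are well prepared if the $\mu^N$ are. To see the latter, write $\mu^N=p\mu'^N+(1-p)\mu''^N$ with $p=1/(2K)$. Then $S(\mu^N)\le pS(\mu'^N)+(1-p)S(\mu''^N)+\log2$, and \eqref{maxent} applies to $\mu''^N\le2\mu^N$.

Let $A_N$ be events whose probabilities are bounded below along a subsequence. The pair \eqref{fields} takes values in a compact metrizable space. So for each $n$ we can intersect $A_N$ with the event that the pair lies in some ball of radius $1/n$, and keep the probability bounded below. Condition on this intersection, let $n=n(N)\to\infty$ slowly, and pass to a subsequence along which the centers converge. By the previous paragraph we obtain an admissible sequence to which Proposition \ref{key} applies.

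Taking for $A_N$ the whole space shows that a weak solution $\rho$ exists. It is unique by Proposition \ref{uniq}. Taking for $A_N$ the event that the pair \eqref{fields} is at distance more than $\delta$ from $(\rho,\rho^k)$ leads to a contradiction. Hence $\Q^N=\PP_{\mu^N}$ is itself admissible, and $\mu^N_t$ is associated to $\rho(t,\cdot)$.

By \eqref{prod} below, $S(\mu_t^N)$ is nondecreasing in $t$. Integrate the bound of Lemma \ref{lower}, with $\Lambda=\T_N^d$, over the times in $[s,t]$. Use \eqref{prod} and the convergence in Proposition \ref{key}, and let $\ell\to\infty$. This gives
\[
\liminf_{N\to\infty}N^{-d}S(\mu_t^N)\ge\frac1{t-s}\int_s^t\!\!\int h(\rho)\,du\,dt' .
\]
By Lemma \ref{chain}, $\rho$ is continuous in $L^1$. Letting $s\uparrow t$ shows that $\mu_t^N$ is well prepared. Finally, let $G$ be the left side of \eqref{loceq}. Apply \eqref{marton} to $|G-E_{\nu_\gamma^N}G|$, use \eqref{HS}, and let $\int h(\rho(t)|\gamma)\to0$. This proves \eqref{loceq}.
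\end{proof}

The rest of the section proves Proposition \ref{key}. We may pass to subsequences freely.

\subsection{Relative Compactness}
Let $U_t(\eta)$ be Lipschitz in $t$. The exponential martingale associated to $U$ has mean one under $\PP_{\mu^N}$. So \eqref{dom} and Jensen's inequality give, for $s<t$,
\begin{equation}\label{expo}
\E\Big[U_t(\eta_t)-U_s(\eta_s)-\int_s^t\big(\partial_{t'}U+N^2e^{-U}\LL e^U\big)(t',\eta_{t'})\,dt'\Big]\le\log K_N .
\end{equation}
For a probability measure $q$ let $I_b(q)=\sum_\eta c_b(\nabla_b\sqrt q\,)^2$ and $I(q)=\sum_bI_b(q)$. By \eqref{dom}, $q_t$ is Lipschitz in $t$. Taking $U_t=\frac12\log q_t$ we get
\begin{equation}\label{prod}
S(q_s)+N^2\int_s^tI(q_{t'})\,dt'\le S(q_t)+2\log K_N,\qquad\text{so}\qquad\int_0^TI(q_t)\,dt\le CN^{d-2}.
\end{equation}
Here and in Lemma \ref{fritz} we may assume $q_t>0$: apply the argument to $(1-\eps)\Q^N+\eps\PP_{\nu_{1/2}}$, which satisfies \eqref{dom} for another initial law, and let $\eps\to0$.

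Now let $G_t(\eta)$ be Lipschitz in $t$ with $|\nabla_bG|\le C/N$. For $|\lambda|\le1$ we have $N^2e^{-\lambda G}\LL e^{\lambda G}\le\lambda N^2\LL G+C\lambda^2N^d$. Take $U=\lambda G$ in \eqref{expo}, and let $N\to\infty$ and then $\lambda\to0^\pm$. We obtain
\begin{equation}\label{dynkin}
\E\Big[G_t(\eta_t)-G_0(\eta_0)-\int_0^t(\partial_{t'}+N^2\LL)G\,dt'\Big]=o(N^d).
\end{equation}

Along a subsequence, $\E[\tau_{[Nu]}F(\eta_t)]$ converges weak-$*$ for every local $F$. The limit is the expectation $\langle F\rangle$ of $F$ under a translation invariant probability measure $\mu_{t,u}$ on $\{0,1\}^{\Z^d}$. In particular $\langle\eta(0)\rangle=\rho$ and $\langle g\rangle=w$. We write $(\cdot,\cdot)$ for $(\cdot,\cdot)_{\mu_{t,u}}$.

If $f(\eta^b)=-f(\eta)$, then $E_q[c_bf]=-\frac12\sum_\eta c_bf\,\nabla_bq$. By Schwarz's inequality,
\begin{equation}\label{schwarz}
E_q[c_bf]^2\le I_b(q)\,E_q[c_bf^2].
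\end{equation}
So for a local form $v$ the functions $N\,\E[\tau_{[Nu]}\sum_jc_jv_j(\eta_t)]$ are bounded in $L^2(dt\,du)$. This shows first that $\mu_{t,u}$ is reversible. Next, let $\mathcal J(v)$ be the weak limit of these functions along a subsequence. For finitely many continuous $\phi_i(t,u)$ and local forms $v^i$, \eqref{schwarz} and \eqref{prod} give
\[
\Big|\iint\sum_i\phi_i\mathcal J(v^i)\Big|^2\le C\iint\Big(\sum_i\phi_iv^i,\sum_i\phi_iv^i\Big).
\]
By the Riesz theorem there are forms $\omega=\omega(t,u)$ with $\iint(\omega,\omega)<\infty$ and $\mathcal J(v)=(\omega,v)$. Lattice shifts do not affect weak limits. Therefore, for every bond $b$ of $\Z^d$ and every local $f$ with $f(\eta^b)=-f(\eta)$,
\begin{equation}\label{omega}
N\,\E\big[\tau_{[Nu]}(c_bf)(\eta_t)\big]\rightharpoonup\tfrac12\langle c_bf\omega_b\rangle\quad\text{in }L^2(dt\,du).
\end{equation}

We draw three consequences. First, take $G=\sum_x\phi(x/N)\eta(x)$ in \eqref{dynkin}, and put $J_j=(\omega,\xi^j)\in L^2$. The mean of $N^{-d}G(\eta_t)$ converges for every $t$, and $\rho$ has a weakly continuous version such that
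\begin{equation}\label{cont}
\int(\rho(t)-\rho_0)\phi=\int_0^t\!\!\int J\cdot\nabla\phi\qquad\text{for all }t.
\end{equation}
The same holds, with the same $\rho$, if $\Q^N$ is conditioned on events of probability bounded below, because the conditioned sequence is still admissible. So $N^{-d}G(\eta_t)$ cannot exceed $\int\phi\rho(t)+\delta$, or fall below $\int\phi\rho(t)-\delta$, with probability bounded below. Thus $q_t$ is associated to $\rho(t,\cdot)$ for every $t$.

Second, take $G=N^{-1}\sum_x\phi(t,x/N)\tau_xF$. Then \eqref{dynkin} and \eqref{omega} give
\begin{equation}\label{orth}
(\omega,\mathrm dF)=0\quad\text{almost everywhere, for every local }F.
\end{equation}

Third, there are finite sets of bonds $\mathcal B_i$ and local functions $V_i$ such that
\begin{equation}\label{Vi}
\tau_{e_i}g-g=\sum_{b\in\mathcal B_i}c_b\nabla_bV_i .
\end{equation}
Indeed, let $\mathcal B_i$ consist of the bonds used in the finite list for $M\cup(M+e_i)$. The operator $\sum_{b\in\mathcal B_i}c_b\nabla_b$ is a symmetric matrix on the configurations of a finite box. A permutation of $M\cup(M+e_i)$ taking $M$ to $M+e_i$ maps $\{g=1\}$ onto $\{\tau_{e_i}g=1\}$, and it keeps each of these configurations in its communicating class. So $\tau_{e_i}g-g$ is orthogonal to the kernel of the matrix, which proves \eqref{Vi}. By \eqref{omega},
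\begin{equation}\label{gradw}
\partial_{u_i}w=\mathcal G_i(\omega):=\frac12\sum_{b\in\mathcal B_i}\langle c_b\,\nabla_bV_i\;\omega_b\rangle,\qquad\text{and so}\qquad w\in L^2(0,T;H^1).
\end{equation}

\subsection{One-Block and Two-Blocks Estimates}
Let $\Av_nF=|\Lambda_n|^{-1}\sum_{z\in\Lambda_n}\tau_zF$, and write $rN$ for its integer part.

\begin{lemma}\label{blocks}
For almost every $(t,u)$, the restriction of $\mu_{t,u}$ to the configurations containing an occupied translate of $M$ is a multiple of $\nu_{\rho(t,u)}$. Moreover, for $\phi$ smooth, $F$ local and $0<r<1/2$,
\begin{equation}\label{twoblocks}
\limsup_{N\to\infty}\Big|\iint\phi\;\E\big[\tau_{[Nu]}(g\Av_{rN}F)(\eta_t)\big]-\iint\phi\,w\,\tilde F(\rho)\Big|\le C(\phi,F)\,r .
\end{equation}
\end{lemma}

\begin{proof}
By translation invariance, almost every configuration with one occupied translate of $M$ has infinitely many. Any such $\eta$ is joined to $\eta^{x,y}$ by an allowed path. Partition these configurations according to the first path which works, in some enumeration. Reversibility then shows that the restricted measure is invariant under $\eta\mapsto\eta^{x,y}$. By de Finetti's theorem it equals $\int_{(0,1]}\nu_\alpha\,\lambda_{t,u}(d\alpha)$ for a finite measure $\lambda_{t,u}$.

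Put $\Psi_N(z)=N^{-d}\int_0^T\sum_x\phi(t,x/N)\,\E[\tau_x(g\,\tau_zF)(\eta_t)]\,dt$. Shifting $x$ by $e_i$ gives
\[
\Psi_N(z)-\Psi_N(z+e_i)=N^{-d}\int_0^T\sum_x\phi(t,x/N)\,\E\big[\tau_x\big((\tau_{e_i}g-g)\,\tau_{z+e_i}F\big)\big]dt+O(1/N).
\]
Choose $R$ so large that, for $z\notin\Lambda_R$, the function $\tau_zF$ depends neither on $M$ nor on the endpoints of the bonds in $\bigcup_i\mathcal B_i$. By \eqref{Vi}, \eqref{schwarz} and \eqref{prod}, the difference above is $O(1/N)$ uniformly in $z,z+e_i\notin\Lambda_R$. Every $z\in\Lambda_{rN}\setminus\Lambda_R$ is joined to a site $z_0\in\Lambda_{R+1}\setminus\Lambda_R$ by at most $drN$ steps outside $\Lambda_R$. For each of these finitely many $z_0$,
\[
\Psi_N(z_0)\to\iint\phi\int\alpha^k\tilde F(\alpha)\,\lambda_{t,u}(d\alpha).
\]
This proves \eqref{twoblocks} with $w\tilde F(\rho)$ replaced by $\int\alpha^k\tilde F\,d\lambda_{t,u}$.

Take $F=\eta(0)$. Since $q_t$ is associated to $\rho(t,\cdot)$, the variable $\tau_{[Nu]}\Av_{rN}F(\eta_t)$ converges in probability to the mean of $\rho(t,\cdot)$ over the cube
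\[
Q_r(u)=u+[-r,r]^d .
\]
Letting $r\to0$ gives $\int\alpha^k(\alpha-\rho)\,d\lambda_{t,u}=0$. The same argument for a mobile cluster with one more site gives $\int\alpha^{k+1}(\alpha-\rho)\,d\lambda_{t,u}=0$. Hence $\int\alpha^k(\alpha-\rho)^2d\lambda_{t,u}=0$, and $\lambda_{t,u}$ is a multiple of $\delta_\rho$.
\end{proof}

The next lemma says that the two phases do not mix, and that the active one does not disappear. Its proof is postponed to section \ref{persistence}.

\begin{lemma}[Persistence Lemma]\label{persist}
Almost everywhere, either $w=0$ or $w=\rho^k$. For every $\eps>0$, the set of $(t,u)\in(0,T-s)\times\T^d$ such that $w(t,u)\ge\eps$ and $w(t+s,u)=0$ has Lebesgue measure $o(s)$ as $s\to0$.
\end{lemma}

We call $a=w^{1/k}=\rho\,\one_{\{w>0\}}$ the \textbf{active density}. By Lemmas \ref{blocks} and \ref{persist}, $\mu_{t,u}=\nu_{a(t,u)}$ on $\{a>0\}$. By \eqref{gradw}, $\max(a,\eps)\in L^2(0,T;H^1)$ for every $\eps>0$.

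\subsection{The current}
A form is \emph{closed} for $\nu_\alpha$ if, almost surely, its sum along every cycle of allowed exchanges is zero. The following lemma is proved in section \ref{closed}.

\begin{lemma}\label{forms}
Let $0<\alpha<1$, and let $\omega$ be closed for $\nu_\alpha$ with $(\omega,\omega)_{\nu_\alpha}<\infty$. Then, for some $p\in\R^d$, the form $\omega-p\cdot\xi$ lies in the closure of the exact forms.
\end{lemma}

\begin{lemma}\label{fick}
Almost everywhere on $\{a>0\}$ we have $J=-D(a)\nabla a$. Moreover,
\[
\iint_{\{a>0\}}a^{-1}\,\nabla a\cdot D(a)\nabla a<\infty .
\]
\end{lemma}

\begin{proof}
On $\{a=1\}$ both $J$ and $\nabla a$ vanish almost everywhere. Consider a point where $\alpha=a(t,u)\in(0,1)$, outside countably many null sets.

Let $C_0,C_1,\dots,C_n=C_0$ be the cylinders visited by a cycle of allowed exchanges $b_1,\dots,b_n$. Here the cylinders prescribe the configuration on a common box, containing the bonds and the sites on which their rates depend. Put $f_i=(\one_{C_{i-1}}-\one_{C_i})/c_{b_i}$. Then $\sum_ic_{b_i}f_i=0$, so \eqref{omega} gives $\sum_i\langle\one_{C_{i-1}}\omega_{b_i}\rangle=0$. This says that the sum of $\omega$ along the cycle has integral zero over $C_0$. The box is arbitrarily large, so $\omega$ is closed.

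By Lemma \ref{forms} and \eqref{orth}, $\omega$ is the projection of some $p\cdot\xi$ onto the orthogonal complement of the exact forms. By \eqref{GK},
\[
J=\chi(\alpha)D(\alpha)p,\qquad(\omega,\omega)=\chi(\alpha)\,p\cdot D(\alpha)p .
\]
It remains to find $p$. The functional $\mathcal G_i$ is continuous. If $v_b=\nabla_bG$ for all $b\in\mathcal B_i$, with $G$ local, then \eqref{Vi} gives $\mathcal G_i(v)=-\langle(\tau_{e_i}g-g)G\rangle$. Taking $G=\sum_{z\in\Lambda_n}\tau_zF$ and $G=\sum_{z\in\Lambda_n}z_j\eta(z)$, with $n$ large, we get
\[
\mathcal G_i(\mathrm dF)=0,\qquad\mathcal G_i(\xi^j)=-\delta_{ij}\,k\alpha^{k-1}\chi(\alpha).
\]
Since $\nabla w=ka^{k-1}\nabla a$, \eqref{gradw} yields $\nabla a=-\chi(\alpha)p$. Thus $J=-D(a)\nabla a$ and $\nabla a\cdot D(a)\nabla a=\chi(a)(\omega,\omega)$.
\end{proof}

\subsection{Identification of Limit Points}
Only the next lemma uses the hypothesis on the initial data.

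\begin{lemma}\label{initial}
As $s\to0$, $\ s^{-1}\int_0^s\!\int(\rho-a)\,du\,dt\to0$.
\end{lemma}

\begin{proof}
Suppose that $q_0$ is well prepared. By \eqref{prod} and \eqref{HS}, for every continuous $\gamma:\T^d\to(0,1)$,
\[
\limsup_{N\to\infty}N^{-d}H(q_t|\nu_\gamma^N)\le\int\big\{h(\rho(t)|\gamma)+h(\rho(t))-h(\rho_0)\big\}.
\]
The right side is affine and weakly continuous in $\rho(t)$, so it tends to $\int h(\rho_0|\gamma)$ as $t\to0$. Apply \eqref{marton} to $N^{-d}\sum_x\phi(t,x/N)\tau_xg$, for an arbitrary continuous $\phi$ with $|\phi|\le1$. We get
\[
\limsup_{s\to0}\frac1s\int_0^s\|w(t)-\gamma^k\|_{L^1}\,dt\le k\Big(\int h(\rho_0|\gamma)\Big)^{1/2}.
\]
Since $\gamma$ is arbitrary, $s^{-1}\int_0^s\|a(t)-\rho_0\|_{L^1}dt\to0$. As $\int\rho(t)=\int\rho_0$, the lemma follows.

Suppose now that $\rho_0\notin(0,\rho_*]$ almost everywhere. Where $w=0$ we have $\rho\le\rho_*$, by the definition of $\rho_*$. Hence $(\rho-\rho_*)_+^k\le w$. Let $\iota_r$ be a smooth mollifier at scale $r=\sqrt s$. By Jensen's inequality, $(\rho*\iota_r-\rho_*)_+^k\le w*\iota_r$. By \eqref{cont} and \eqref{gradw},
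\[
\sup_{t\le s}\|(\rho(t)-\rho_0)*\iota_r\|_{L^2}^2+\frac1s\int_0^s\|w*\iota_r-w\|_{L^2}^2\,dt\le C\int_0^s\!\!\int\big(|J|^2+|\nabla w|^2\big)\to0 .
\]
Therefore $s^{-1}\int_0^s\!\int\big((\rho_0-\rho_*)_+^k-w\big)_+\to0$. So the part of $(0,s)\times\T^d$ where $\rho_0>\rho_*$ and $w=0$ has measure $o(s)$. Finally, $\int_{\{\rho_0=0\}}\rho(t)\to0$ by weak continuity.
\end{proof}

For each $n$ choose a smooth nondecreasing function $\zeta_n$ on $[0,\infty)$ such that
\begin{equation}\label{zeta}
\zeta_n=0\text{ near }0,\qquad\zeta_n=1\text{ on }[1/n,\infty),\qquad\zeta_n'(z)\le\frac1{nz}.
\end{equation}
This is possible because $1/z$ is not integrable at $0$.

\begin{proof}[Proof of Proposition \ref{key}]
Let $\beta(z)=\int_0^z\zeta_n$, and let $\eps>0$ be such that $\zeta_n=0$ on $[0,\eps]$. Recall that $a\in\{0,\rho\}$. By convexity,
\[
\beta(a(t+s))-\beta(a(t))\ge\zeta_n(a(t))\big(\rho(t+s)-\rho(t)\big)-\one\{a(t)\ge\eps,\ a(t+s)=0\}.
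\]
For almost every $t$ we have $\zeta_n(a(t))\in H^1$. By \eqref{cont}, the integral in $u$ of the first term on the right is $\int\nabla\zeta_n(a(t))\cdot\int_t^{t+s}J$. Integrate over $t\in(0,t_1)$, divide by $s$, and let $s\to0$. The indicator disappears by the Persistence Lemma. By Lemma \ref{initial}, $s^{-1}\int_0^sa\,dt$ converges weakly to $\rho_0$, so $\liminf_s s^{-1}\int_0^s\!\int\beta(a)\ge\int\beta(\rho_0)$ by convexity. Hence, for almost every $t_1$,
\[
\int\beta(a(t_1))-\int\beta(\rho_0)\ge\int_0^{t_1}\!\!\int\zeta_n'(a)\nabla a\cdot J\ge-\frac1n\iint_{\{a>0\}}a^{-1}\,\nabla a\cdot D(a)\nabla a .
\]
Let $n\to\infty$. By Lemma \ref{fick}, $\int a(t_1)\ge\int\rho_0=\int\rho(t_1)$. Since $a\le\rho$, we conclude that $a=\rho$ almost everywhere.

Where $\rho=0$ we have $\mu_{t,u}=\nu_0$ and $J=0$. So $\mu_{t,u}=\nu_{\rho(t,u)}$ almost everywhere, and $\rho$ is a weak solution by \eqref{cont} and Lemma \ref{fick}.
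\end{proof}

\section{Persistence Lemma}\label{persistence}

This section proves Lemma \ref{persist}. We show that the relative entropy in a box cannot grow quickly, and that it is small when the box looks locally like equilibrium. We write $q^\Lambda$ for the marginal of $q$ on $\Lambda$.

\subsection{Local entropy estimate}

\begin{lemma}\label{fritz}
Let $\Q^N$ satisfy \eqref{dom}, let $0<\alpha<1$, and put $H_L(t)=H(q_t^{\Lambda_L}|\nu_\alpha)$. For $L$ large, $4L<N$ and $s<t$,
\[
H_L(t)\le H_{2L}(s)+8\log K_N+C_\alpha(t-s)N^2L^{d-2}.
\]
\end{lemma}

\begin{proof}
Let $R\ge1$ bound the diameter of the set formed by a bond $b$ and the sites on which $c_b$ depends. Put $n_0=[L/R]$ and $B_n=\Lambda_{L+nR}$ for $0\le n\le n_0$. Let $f_n$ be the density of $q_t^{B_n}$ with respect to $\nu_\alpha$. Define
\[
\Theta_n=\tfrac14(1-n/n_0)^2,\qquad\theta_n=\Theta_n-\Theta_{n+1},\qquad U_t=\frac12\sum_{n<n_0}\theta_n\log f_n .
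\]
Then $\E[\partial_tU]=0$ and $\frac18H_L\le\E[U]\le\frac18H_{2L}$. By \eqref{expo} it is enough to prove, for each bond $b$ meeting $B_{n_0-1}$, that
\begin{equation}\label{bond}
E_{q_t}\big[c_b(e^{\nabla_bU}-1)\big]\le C_\alpha n_0^{-2}.
\end{equation}

Let $n$ be the first index such that $b$ meets $B_n$, and put $x_i=\nabla_b\log f_i$. Then $x_i=0$ for $i<n$. With $\eps=\theta_n/(2-2\Theta_{n+1})\le\theta_n\le1/4$, convexity gives
\[
e^{\nabla_bU}-1\le\sum_{n<i<n_0}\theta_i(e^{x_i/2}-1)+(1-\Theta_{n+1})(e^{\eps x_n}-1).
\]
Put $f=f_{n+1}$ and $I=\int c_b(\nabla_b\sqrt f)^2d\nu_\alpha\le C$. For $i>n$ the box $B_i$ contains $b$ and the sites on which $c_b$ depends. By convexity of the Dirichlet form,
\[
E_{q_t}[c_b(e^{x_i/2}-1)]=-\frac12\int c_b(\nabla_b\sqrt{f_i})^2d\nu_\alpha\le-\frac I2 .
\]
For the last term write $x=x_n$, $y=e^{\eps x}-1$ and $f^b(\eta)=f(\eta^b)$. Since $x(\eta^b)=-x(\eta)$,
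\[
E_{q_t}[c_by]=\int_{\{x>0\}}c_b\,y\,(f-e^{-\eps x}f^b)\,d\nu_\alpha\le\int_{\{x>0\}}c_b\big(y^2f+2y\sqrt f\,|\nabla_b\sqrt f|\big)d\nu_\alpha .
\]
We used $A^2-B^2\le2A(A-B)$ and $2(1-e^{-\eps x/2})\le y$. On $\{x>0\}$ we have $y\le4\eps e^{x/2}$. At most one endpoint of $b$ lies outside $B_n$, so the density of $q_t^{B_n\cup b}$ is at most $f_n/\chi(\alpha)$. Therefore
\[
\int fe^x\,d\nu_\alpha\le\chi(\alpha)^{-1}\int f_n(\eta^b)\,d\nu_\alpha=\chi(\alpha)^{-1}.
\]
Altogether, the left side of \eqref{bond} is at most
\[
-\tfrac12\Theta_{n+1}I+C_\alpha\big(\theta_n^2+\theta_n\sqrt I\,\big).
\]
If $n<n_0-1$, this is at most $C_\alpha'\theta_n^2/\Theta_{n+1}\le C_\alpha''n_0^{-2}$. If $n=n_0-1$, then $\theta_n=1/(4n_0^2)$. This proves \eqref{bond}.
\end{proof}

\subsection{One-Block estimate for the entropy}
Let $\eta^\ell=\Av_\ell\eta(0)$, and let $\mathcal E_\ell$ be the event that $\Lambda_\ell$ contains an occupied translate of $M$.

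\begin{lemma}\label{lower}
There are constants $C_\ell$ and $\eps_\ell\to0$ such that, for $N$ large, every probability measure $q$ on $\{0,1\}^{\T_N^d}$ and every cube $\Lambda\subset\T^d_N$,
\[
S(q^\Lambda)\ge\sum_{x\in\Lambda}E_q\big[\tau_x\big(\one_{\mathcal E_\ell}h(\eta^\ell)\big)\big]-\eps_\ell|\Lambda|-C_\ell\big(I(q)+N^{d-1}\big).
\]
\end{lemma}

\begin{proof}
Tile $\Lambda$, up to a boundary layer, by translates $B$ of $\Lambda_\ell$. Conditioning reduces entropy, so $S(q^\Lambda)\ge\sum_BS(\eta_B\,|\,\eta_{B^c})$. Condition further on the number $n$ of particles in $B$, and on whether $B$ contains an occupied translate of $M$.

If it does, the conditional law $p$ lives on the set $\Sigma_n$ of configurations of $B$ with $n$ particles and such a translate. Fixing the position of the translate gives
\[
\log|\Sigma_n|\ge\log\binom{|B|-k}{n-k}\ge|B|\big(h(n/|B|)-\eps_\ell\big),
\]
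with $\eps_\ell\to0$ independent of $n$. The logarithmic Sobolev inequality on a finite complete graph gives
\[
\log|\Sigma_n|-S(p)\le C_\ell\sum_{\sigma,\sigma'\in\Sigma_n}\big(\sqrt{p(\sigma)}-\sqrt{p(\sigma')}\big)^2 .
\]
Multiply by the probability of the conditioning and sum. Any $\sigma,\sigma'\in\Sigma_n$ are joined by an allowed path from the finite list for $B$. So the total error is at most $C_\ell\sum_bI_b(q)$, where $b$ ranges over the bonds within a distance $C_\ell$ of $B$. Sum over $B$, and average over the translates of the tiling.
\end{proof}

For $0<\alpha<1$ define the nonnegative local function
\[
X=X_{\ell,\alpha}=h(\eta^\ell|\alpha)+\one_{\mathcal E_\ell^c}.
\]
The sum $H(q^\Lambda|\nu_\alpha)+S(q^\Lambda)$ is affine in the mean number of particles in $\Lambda$, and $h\le1$. So Lemma \ref{lower} gives
\begin{equation}\label{upper}
H(q^\Lambda|\nu_\alpha)\le\sum_{x\in\Lambda}E_q[\tau_xX]+\eps_\ell|\Lambda|+C_{\ell,\alpha}\big(I(q)+N^{d-1}\big).
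\end{equation}
Note also that $\tilde X_{\ell,\alpha}(\alpha')\to h(\alpha'|\alpha)$ as $\ell\to\infty$, boundedly, for $0<\alpha'\le1$.

\subsection{Proof of Lemma \ref{persist}}
Fix $\alpha,\kappa\in(0,1)$ and $0<r<1/4$. Put $\sigma=\kappa/C_\alpha$, with $C_\alpha$ from Lemma \ref{fritz}, and $C_0=2^{1+d/2}k$. Let $\mathcal A=\mathcal A(\alpha,\kappa,r)$ be the set of points $(t,u)$ such that
\[
\fint_{Q_r(u)}|w(t',u')-\alpha^k|\,du'>C_0\sqrt\kappa
\]
for a set of times $t'\in(t,t+\sigma r^2)\cap(0,T)$ of positive measure. Put $L=[rN]$ and $Y_u=\tau_{[Nu]}\Av_{2L}X_{\ell,\alpha}$.

\begin{lemma}\label{nice}
If $\eps_\ell\le\kappa$, then $\Q^N[Y_u(\eta_t)\le\kappa]\to0$ for almost every $(t,u)\in\mathcal A$.
\end{lemma}

\begin{proof}
By \eqref{prod}, $\sum_NN^{-d}\int_0^TI(q_t)\,dt<\infty$. So $I(q_t)=o(N^d)$ for almost every $t$. Fix such a $t$, and suppose that the probability is bounded below along a subsequence. We show that $(t,u)\notin\mathcal A$.

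Let $\Psi=\min\{1,(2-Y_u/\kappa)_+\}$, and let $\Q'=Z^{-1}\Psi(\eta_t)^2\Q^N$, where $Z$ is the normalization. Since $Z$ is bounded below, $\Q'$ is admissible with the same limit $w$. Denote its marginals by $q'$. As $|\nabla_b\Psi|\le CN^{-d}$, we have $I(q'_t)=o(N^d)$. Also $Y_u\le2\kappa$ almost surely under $q_t'$. By \eqref{upper}, the relative entropy of $q_t'$ in the box $[Nu]+\Lambda_{2L}$ is at most $(3\kappa+o(1))|\Lambda_{2L}|$.

Apply Lemma \ref{fritz} to $\Q'$. For $t<t'<t+\sigma r^2$, the relative entropy of $q'_{t'}$ in $[Nu]+\Lambda_L$ is at most $(2^{d+2}\kappa+o(1))|\Lambda_L|$. Let $\phi(t',u')$ be continuous, with $|\phi|\le1$ and with spatial support in the interior of $Q_r(u)$. By \eqref{marton},
\[
\Big|E_{q'_{t'}}\Big[\frac1{|\Lambda_L|}\sum_x\phi(t',x/N)(\tau_xg-\alpha^k)\Big]\Big|\le C_0\sqrt\kappa+o(1).
\]
Integrate in $t'$ over any subinterval, let $N\to\infty$, and take the supremum over $\phi$. This shows that $(t,u)\notin\mathcal A$.
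\end{proof}

\subsubsection{\textbf{The phases do not mix}}
Let $\phi\ge0$ be smooth. Since $gY\ge\kappa(g-\one\{Y\le\kappa\})$ for $Y\ge0$, Lemma \ref{nice} and \eqref{twoblocks} give
\[
\kappa\iint_{\mathcal A}\phi w\le\liminf_{N\to\infty}\iint\phi\;\E\big[(\tau_{[Nu]}g\;Y_u)(\eta_t)\big]\le\iint\phi\,w\,\tilde X_{\ell,\alpha}(\rho)+C(\phi,\ell,\alpha)\,r .
\]
As $r\to0$, the mean of $|w-\alpha^k|$ over $(t,t+\sigma r^2)\times Q_r(u)$ converges in $L^1$ to $|w(t,u)-\alpha^k|$. So along a sequence $r\to0$, almost every point where $|w-\alpha^k|>C_0\sqrt\kappa$ eventually lies in $\mathcal A$. Let $r\to0$ and then $\ell\to\infty$. Since $\phi$ is arbitrary,
\[
\kappa\,w\,\one\{|w-\alpha^k|>C_0\sqrt\kappa\}\le w\,h(\rho|\alpha)\quad\text{almost everywhere.}
\]
This holds simultaneously for all rational $\alpha$ and $\kappa$. At a point where $w>0$, choose $\alpha$ with $h(\rho|\alpha)<\kappa$ and let $\kappa\to0$. We find $w=\rho^k$, which is the first assertion of Lemma \ref{persist}. In particular $a$ is well defined, and $\mu_{t,u}=\nu_a$ on $\{a>0\}$.

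\subsubsection{\textbf{The active phase does not disappear}}
By Lemma \ref{nice}, $\liminf_N\E[Y_u(\eta_t)]\ge\kappa$ almost everywhere on $\mathcal A$. The weak-$*$ limit of $\E[Y_u(\eta_t)]$ is $\fint_{Q_{2r}(u)}\langle X\rangle$, so this limit is at least $\kappa$ on $\mathcal A$. Letting $\ell\to\infty$, we obtain
\begin{equation}\label{onA}
\fint_{Q_{2r}(u)}\big\{h(a(t,u')|\alpha)+C'_\alpha\one\{a(t,u')=0\}\big\}\,du'\ge\kappa\quad\text{almost everywhere on }\mathcal A,
\end{equation}
where $C'_\alpha=\sup_\ell\|X_{\ell,\alpha}\|_\infty$.

Put $O_r(t,u)=\fint_{Q_r(u)}|w(t,u')-w(t,u)|\,du'$. Then $O_r\le Cr\,W_r$, where $W_r=\int_0^1\fint_{Q_{\lambda r}(u)}|\nabla w|\,d\lambda$. By \eqref{gradw}, $W_r$ converges in $L^2(dt\,du)$ as $r\to0$. So the functions $W_r^2$ are uniformly integrable, and for every $\delta>0$
\begin{equation}\label{osc}
|\{O_r\ge\delta\}|\le\frac{C^2r^2}{\delta^2}\iint W_r^2\,\one\{W_r\ge\delta/(Cr)\}=o(r^2).
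\end{equation}

Fix $\eps>0$. Choose $\kappa$ such that $C_0\sqrt\kappa\le\eps/4$, and such that $h(\alpha'|\alpha)\le\kappa$ implies $|\alpha'^k-\alpha^k|\le\eps/4$. Choose a finite set $\mathcal N\subset(0,1)$ such that each $\alpha'\in[0,1]$ satisfies $h(\alpha'|\alpha)\le\kappa/2$ for some $\alpha\in\mathcal N$. Relate $r$ and $s$ by $s=\frac12r^2\min_{\alpha\in\mathcal N}\kappa/C_\alpha$.

Suppose that $w(t,u)\ge\eps$, and take $\alpha\in\mathcal N$ with $h(a(t,u)|\alpha)\le\kappa/2$. By uniform continuity there is $\delta=\delta(\eps)>0$ such that $O_{2r}(t,u)<\delta$ forces the left side of \eqref{onA} to be less than $\kappa$. In that case, outside a null set, $(t,u)\notin\mathcal A(\alpha,\kappa,r)$. For almost every $t$, the time $t+s$ is a Lebesgue point of the map $t'\mapsto w(t')\in L^1$. Hence
\[
\fint_{Q_r(u)}w(t+s,u')\,du'\ge\alpha^k-\eps/4\ge\eps/2 .
\]
If also $w(t+s,u)=0$, then $O_r(t+s,u)\ge\eps/2$. So the set in Lemma \ref{persist} has measure at most $|\{O_{2r}\ge\delta\}|+|\{O_r\ge\eps/2\}|$, which is $o(s)$ by \eqref{osc}. \qed

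\section{Closed Forms}\label{closed}

In this section we prove Lemma \ref{forms}. The norm $\|\cdot\|$ is that of $L^2(\nu_\alpha)$. We write $E_A$ for the conditional expectation given the sites of $A$, and $E_l=E_{\Lambda_l}$. Set $\omega_j=0$ on $\{c_j=0\}$, so that $\|\omega_j\|<\infty$.

\subsection{Extension to all exchanges}
Almost every $\eta$ has infinitely many occupied translates of $M$. For a finite permutation $\pi$, let $\omega_\pi(\eta)$ be the sum of $\omega$ along an allowed path from $\eta$ to $\pi\eta$. Since $\omega$ is closed, this depends only on the endpoints. For a transposition we write $\omega_{x,y}$. It agrees with the given form on allowed exchanges. We claim that
\begin{equation}\label{path}
\|\tau_zg\cdot\omega_{x,y}\|\le C(1+|z-x|+|x-y|)\qquad\text{if }x,y\notin M+z .
\end{equation}

Choose $R\ge1$ with $M\subset\Lambda_{R-1}$. Call a permutation \emph{elementary at $z$} if it is supported in $z+\Lambda_{R+2}$ and maps $M+z$ onto $M+z'$ with $|z'-z|\le1$. For such a $\pi$ we have $\|\tau_zg\cdot\omega_\pi\|\le C$, because the path can be taken from a finite list and exchanges preserve $\nu_\alpha$. So it suffices to write the transposition of $x$ and $y$ as a product of $O(1+|z-x|+|x-y|)$ permutations, each elementary at the current position of the cluster.

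Mark $x$ and $y$, and let the marks move with the permutations. A step of the cluster in direction $e$ is a permutation of $z+\Lambda_{R+1}$ which acts on $z+\Lambda_R$ as the translation by $e$. Before each step, a mark lying in $z+(\Lambda_{R+1}\setminus\Lambda_R)$ is moved by a transposition to an unmarked site of $z+(\Lambda_R\setminus M)$. Marks in $z+\Lambda_R$ then travel with the cluster, and the other marks stay in place. Walk towards $x$, and then towards $y$, until both marks have been collected. Exchange them, and undo all the previous permutations. This proves \eqref{path}.

The extended form need not be square integrable, but its conditional expectations are well controlled:
\begin{equation}\label{cond}
\|E_l\,\omega_{x,y}\|\le C\big(|x-y|+\operatorname{dist}(x,\Lambda_l^c)\big),\qquad x,y\in\Lambda_l .
\end{equation}
To see this, choose disjoint translates $M+z_n\subset\Lambda_l^c$, $n\ge1$, with $|z_n-x|\le\operatorname{dist}(x,\Lambda_l^c)+Cn$. Let $A_n$ be the event that $M+z_n$ is the first of them to be occupied. This event is independent of the sites in $\Lambda_l$, and $\nu_\alpha(A_n)\le(1-\alpha^k)^{n-1}$. The conditional Schwarz inequality gives
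\[
\big\|E_l|\omega_{x,y}|\big\|\le\sum_n\nu_\alpha(A_n)^{1/2}\,\|\tau_{z_n}g\cdot\omega_{x,y}\| .
\]
By \eqref{path}, $\omega_{x,y}$ is integrable and \eqref{cond} holds.

\subsection{Approximation by exact forms}
For permutations $\pi$ of $\Lambda=\Lambda_{2n+1}$, the quantity $E_\Lambda\omega_\pi$ depends only on the initial and final configurations in $\Lambda$, and it is additive. So there is a function $G$ of the configuration in $\Lambda$ such that $\nabla_{x,y}G=E_\Lambda\omega_{x,y}$ for $x,y\in\Lambda$. Normalize $G$ to have mean zero given the number of particles. The spectral gap of the exclusion process on the complete graph \cite{Q} and \eqref{cond} give
\[
\|G\|^2\le\frac C{|\Lambda|}\sum_{x,y\in\Lambda}\|\nabla_{x,y}G\|^2\le Cn^{d+2}.
\]
Put $G_l=E_lG$. Then $\nabla_{x,y}G_l=E_l\omega_{x,y}$ for $x,y\in\Lambda_l$. By orthogonality of martingale increments, there is $l\in[n,2n]$ such that
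\begin{equation}\label{incr}
\|G_{l+1}-G_l\|^2\le Cn^{d+1}.
\end{equation}
We study the exact form $|\Lambda_l|^{-1}\mathrm dG_l$ as $n\to\infty$. Its $j$-th component is
\[
|\Lambda_l|^{-1}\sum_x\tau_{-x}\nabla_{x,x+e_j}G_l .
\]

\subsubsection{\textbf{Bonds inside the box}}
For these bonds the summand is $E_{\Lambda_l-x}\,\omega_{0,e_j}$. Fix $l_0$ so large that $c_j$ depends only on $\Lambda_{l_0}$. If $\Lambda_{l_0}\subset\Lambda_l-x$, then on $\{c_j>0\}$ the summand equals $E_{\Lambda_l-x}\omega_j$. This is within $\|E_{l_0}\omega_j-\omega_j\|$ of $\omega_j$. The other summands are $O(n^{d-1})$ in number, and by \eqref{cond} their norms are at most $C(l_0)$. Letting $n\to\infty$ and then $l_0\to\infty$, we see that the inner bonds contribute $\omega$ in the limit.

\subsubsection{\textbf{Bonds across the boundary}}
Consider the face $\Gamma=\{x\in\Lambda_l:x_j=l\}$. The opposite face is treated in the same way. Let $\partial_xF$ be the value of $F$ at $\eta(x)=1$ minus its value at $\eta(x)=0$. The face contributes $(\eta(e_j)-\eta(0))R_n$, where
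\[
R_n=|\Lambda_l|^{-1}\sum_{x\in\Gamma}\tau_{-x}\partial_xG_l .
\]
The function $R_n$ depends only on the sites in $\mathbb H=\{z:z_j\le0\}\setminus\{0\}$.

For $x\in\Gamma$ and $y=x+e_j$ write $E_{\Lambda_l\cup\{y\}}G=G_l+P_y$. Then $P_y$ is the projection of $G_{l+1}-G_l$ onto the functions $(\eta(y)-\alpha)F$, with $F$ depending on $\Lambda_l$. These subspaces are mutually orthogonal, so $\sum_y\|P_y\|^2\le Cn^{d+1}$ by \eqref{incr}. Moreover $\nabla_{x,y}G_l=E_{\Lambda_l\cup\{y\}}\omega_{x,y}-\nabla_{x,y}P_y$, and the first term has bounded norm by \eqref{cond} for $\Lambda_{l+1}$. Since $\|\nabla_{x,y}G_l\|^2=2\chi(\alpha)\|\partial_xG_l\|^2$, we get
\begin{equation}\label{face}
\sum_{x\in\Gamma}\|\partial_xG_l\|^2\le Cn^{d+1}.
\end{equation}
By Schwarz's inequality, $\|R_n\|\le C$.

Fix $z,z'\in\mathbb H$. If $x+z$ and $x+z'$ lie in $\Lambda_l$, then
\[
\nabla_{z,z'}\tau_{-x}\partial_xG_l=\tau_{-x}\partial_xE_l\,\omega_{x+z,x+z'},
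\]
and by \eqref{cond} this has norm at most $C(z,z')$. There are $O(n^{d-2})$ other sites $x\in\Gamma$, and none if $d=1$. By \eqref{face} they contribute $O(n^{-1/2})$. Hence $\|\nabla_{z,z'}R_n\|\to0$. So every weak limit of $R_n$ is a function of the sites in $\mathbb H$ which is invariant under their finite permutations. By the Hewitt--Savage law it is constant.

Thus, along a subsequence, $|\Lambda_l|^{-1}\mathrm dG_l$ converges weakly to $\omega-p\cdot\xi$ for some $p\in\R^d$. The closure of the exact forms is a closed subspace, hence weakly closed. This proves Lemma \ref{forms}. \qed

\section{Uniqueness of Weak Solutions}\label{unique}

We include a proof because $D$ is a matrix and is only assumed to be measurable. Let $\rho$ be a weak solution and $J=-D(\rho)\nabla\rho\in L^2$. We start with a chain rule of the type in \cite{AL}.

\begin{lemma}\label{chain}
Let $\beta$ be smooth with $\beta''=0$ near $0$, and let $\phi$ be smooth. For every $t$,
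\[
\int\phi\,\beta(\rho(t))-\int\phi\,\beta(\rho_0)=\int_0^t\!\!\int J\cdot\nabla\big(\phi\,\beta'(\rho)\big).
\]
Moreover $\rho\in C([0,T];L^1)$.
\end{lemma}

\begin{proof}
By linearity assume that $\phi\ge0$ and that $\beta$ is convex. Put $B(t)=\int\phi\beta(\rho(t))$ and $W=\nabla(\phi\beta'(\rho))\in L^2$. By convexity, for almost every $s$ and every $t$,
\[
B(t)-B(s)\ge\int W(s)\cdot\int_s^tJ .
\]
Take $t=s\pm\delta$, integrate against a nonnegative test function of $s$, divide by $\delta$ and let $\delta\to0$. We find $B'=\int W\cdot J$ in distributions. So $B$ agrees almost everywhere with an absolutely continuous function $B_0$.

Now fix any $t$, and average the inequality over $s$ in an interval $\mathcal I$ with endpoint $t$. The right side is at most $\|W\|_{L^2(\mathcal I\times\T^d)}\|J\|_{L^2(\mathcal I\times\T^d)}$ in absolute value. Shrinking $\mathcal I$ gives $B(t)\ge B_0(t)$. Weak continuity of $\rho$ and convexity give $B(t)\le B_0(t)$. This proves the identity.

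Functions $\beta$ of this kind approximate $z^2$ uniformly on $[0,1]$, so $\|\rho(t)\|_{L^2}$ is continuous. With weak continuity, this gives strong continuity.
\end{proof}

\begin{proposition}\label{uniq}
Two weak solutions $\rho$ and $\bar\rho$ with the same initial profile coincide.
\end{proposition}

\begin{proof}
Let $\zeta=\zeta_n$ be as in \eqref{zeta}, and let $\delta<1/2$ be so small that $\zeta=0$ on $[0,2\delta]$. Let $\psi\ge0$ be a smooth probability density supported in $[-\delta,\delta]$, with distribution function $\Psi$. For $r,\bar r\in[0,1]$ define
\[
\Phi(r,\bar r)=\int_0^2\zeta(z)\Psi(r-z)\big(1-\Psi(\bar r-z)\big)dz,\qquad
\Theta(r,\bar r)=\int_0^2\zeta(z)\psi(r-z)\psi(\bar r-z)\,dz .
\]
Differentiating, and integrating by parts in $z$, we find
\[
\partial_r\partial_{\bar r}\Phi=-\Theta,\qquad\partial_r^2\Phi\ge\Theta,\qquad\partial_{\bar r}^2\Phi\ge\Theta-\frac2{n\bar r}.
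\]
Let $\iota\ge0$ be a smooth probability density on $\T^d$, and put
\[
Z(t)=\iint\iota(u-u')\,\Phi\big(\rho(t,u),\bar\rho(t,u')\big)\,du\,du' .
\]
Expanding $\iota$ in a Fourier series writes $Z$ as a superposition of products of two integrals, to each of which Lemma \ref{chain} applies. Hence
\[
Z'=\iint\big\{J(u)\cdot\nabla_u(\iota\,\partial_r\Phi)+\bar J(u')\cdot\nabla_{u'}(\iota\,\partial_{\bar r}\Phi)\big\}\,du\,du' .
\]
In the terms where the derivative falls on $\iota$, use $\nabla_u\iota=-\nabla_{u'}\iota$ and integrate by parts in the other variable. With $e=\nabla\rho\cdot D(\rho)\nabla\rho$ at $u$, and $\bar e$ defined likewise at $u'$, this gives
\[
Z'\le\iint\iota\,\Theta\,\big\{\nabla\rho\cdot(D(\rho)+D(\bar\rho))\nabla\bar\rho-e-\bar e\big\}\,du\,du'+\frac2n\int_{\{\bar\rho>0\}}\frac{\bar e}{\bar\rho}\,du' .
\]
Put $A(r,\bar r)=D(r)+D(\bar r)-2D(r)^{1/2}D(\bar r)^{1/2}$. By Schwarz's inequality the expression in braces is at most $\nabla\rho\cdot A(\rho,\bar\rho)\nabla\bar\rho$.

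Let $G(r,\bar r)=\int_0^r\!\int_0^{\bar r}\Theta A$. The entries of $\Theta A$ are superpositions of products of a bounded Borel function of $r$ and one of $\bar r$, each vanishing near $0$. So the chain rule in $H^1$ applies in each variable, and
\[
\iint\iota\,\Theta\,\nabla\rho\cdot A\nabla\bar\rho\,du\,du'=-\sum_{i,j}\iint(\partial_i\partial_j\iota)(u-u')\,G_{ij}(\rho,\bar\rho)\,du\,du' .
\]
Now $|A|\le C|D(r)^{1/2}-D(\bar r)^{1/2}|$, and $\Theta$ is bounded by a probability density in $r-\bar r$ supported in $[-2\delta,2\delta]$. By continuity of translations in $L^1$, $G\to0$ uniformly as $\delta\to0$.

Integrate in time, let $\delta\to0$, and then let $n\to\infty$. The function $\Phi$ tends to $(r-\bar r)_+$, and the term with $\bar e/\bar\rho$ vanishes by Definition \ref{weak}(ii). Therefore
\[
\iint\iota(u-u')\big(\rho(t,u)-\bar\rho(t,u')\big)_+du\,du'\le\iint\iota(u-u')\big(\rho_0(u)-\rho_0(u')\big)_+du\,du' .
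\]
Letting $\iota$ tend to a Dirac mass gives $\rho\le\bar\rho$. By symmetry, $\rho=\bar\rho$.
\end{proof}

\section{Blocked Configurations}\label{blocked}

In this section we prove Proposition \ref{counter}. In both parts $D(\alpha)$ is a strictly positive scalar for $0<\alpha<1$. For the Kob--Andersen model this is proved in \cite{S1}. So \eqref{pde} reads $\partial_t\rho=\Delta\int_0^\rho D$, and a nonconstant profile is not stationary.

(a) The set $M=\{0,1\}$ is a mobile cluster \cite[Section 2]{GLT}. A reversible measure which excludes the pattern $11$ also excludes $101$, because the exchange $101\to110$ is allowed. So its density is at most $1/3$. The translates of the configuration of period $100$ attain this value.

Given $0\le\rho'<1/3$, take a continuous nonconstant $\rho_0$ with values in $(\rho',1/3)$. Occupy the sites $x\in3\Z\cap[0,N-3]$ independently with probability $3\rho_0(x/N)$, and leave the others empty. This law is associated to $\rho_0$, and no particle ever moves. Such blocked states were already noted in \cite{GLT,S2}.

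(b) Let $\mathcal W_N$ be a union of horizontal and vertical strips of width two which wind around the torus, with spacing of order $\sqrt N$. Let $\mu^N$ be $\nu^N_{\rho_0}$ conditioned on $\mathcal W_N$ being empty. Then $H(\mu^N|\nu^N_{\rho_0})=O(N^{3/2})=o(N^2)$, so $(\mu^N)_N$ is well prepared by Remark \ref{prepared}.

Each site of $\mathcal W_N$ has at most one neighbor outside $\mathcal W_N$. A particle jumping to that site would need it to have a second occupied neighbor, so $\mathcal W_N$ remains empty forever. Each cell of the complement therefore keeps its particles. The cells have diameter $o(N)$, so $\mu_t^N$ is associated to $\rho_0$ for every $t$. \qed

\end{document}
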